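\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,bm}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\cD}{\mathcal D}
\newcommand{\cI}{\mathcal I}
\newcommand{\osc}{\operatorname{osc}}

\begin{document}

\title[Convergence of the immersed boundary method]{Convergence of the immersed boundary method for an elastic fiber in a two-dimensional viscous fluid}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that Peskin's immersed boundary method converges for a closed elastic fiber moving in a two-dimensional periodic Navier--Stokes or Stokes flow, for as long as the exact solution is piecewise smooth. The scheme is the standard fully discrete one, with explicit elastic forces, a collocated or staggered grid of size $h$, and a regularized delta function of width $O(h)$. The tension law may be nonlinear, and the markers may be arbitrarily dense. For time steps $\tau\le c_*h$, the fiber converges in $H^1$ and the velocity in $L^2$ with order $\frac12$, and the enclosed area changes by $O(h)$. For a Hookean fiber in Stokes flow, the fiber converges in the maximum norm with every order below one. The proof compares the numerical velocity with a field whose kink has been moved to one side of the numerical fiber. The resulting force defect is bounded by interface Green's functions and a Fubini-type weighted estimate, a device that Leng and Qiu developed for discontinuous Galerkin methods. This bound contains no factor $|\ln h|$, which Gronwall's inequality would turn into a negative power of $h$.
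\end{abstract}

\maketitle

\section{Introduction}
The immersed boundary (IB) method was introduced by Peskin \cite{p1972} to compute the flow around heart valves, and it is now a standard tool for fluid--structure interaction \cite{gp2020,p2002}. The fluid is discretized on a fixed Cartesian grid of size $h$, and the structure is a chain of markers that moves through this grid. A regularized delta function of width $O(h)$ carries forces from the markers to the grid and velocities back. For thin structures, convergence of the coupled scheme has long been observed in computations but has lacked a proof; see the discussion in \cite{mp2025}.

For a nonlinear evolution problem, one usually deduces convergence from linearized stability, after a small consistency error and an inverse inequality have bounded the error in $W^{1,\infty}$. This route is not available for the IB method. The exact velocity has a kink on the fiber. Its interpolation error at the markers is of size $h$ and oscillates on the scale of the grid, so its derivative along the fiber does not tend to zero. In addition, when the markers are much denser than the grid, some marker forces are invisible to the fluid and cause no dissipation.

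Several parts of the method are well understood. A one-dimensional model was analyzed in \cite{bl1992}, and energy stability was studied in \cite{bgh2007,nfgk2007}. The loss of enclosed area was investigated in \cite{g2012,pp1993}. For the continuous Stokes model, known as the Peskin problem, well-posedness was proved in \cite{lt2019,mrs2019}. For parametric finite element tracking of a curve in a prescribed flow, see \cite{bgv2025}.

The closest convergence results known to us are the following. Mori \cite{m2008} considered the stationary periodic Stokes equations with a \emph{prescribed} curve and a \emph{prescribed} force. For a marker spacing proportional to $h$, he obtained an estimate of the form
\begin{align}
\|u-u_h\|_{L^\infty}\le Ch|\ln h|^{t}\label{mori}
\end{align}
with a fixed power $t$. Liu and Mori \cite{lm2012,lm2014} gave local and $L^p$ refinements. Tong \cite{t2021} studied the singular limit of a mollified Stokes problem with a moving fiber, but without a grid, markers or time steps. Milewski and Peskin \cite{mp2025} proved convergence for an elastically bound particle in a Navier--Stokes fluid, where the continuous model is itself mollified.

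Estimate (\ref{mori}) does not control the feedback of the position error on the force. Let $X$ and $Y$ be the exact and numerical fibers, $F$ the exact force, and $w$ the velocity error. An energy argument for the coupled problem meets the term
\begin{align}
\int F\cdot\big(w(Y)-w(X)\big)\,d\theta,\label{defect}
\end{align}
where $w$ is controlled only in $H^1$. This term causes two losses. First, it is of the order of the square root of $|Y-X|$. Second, the markers may cluster, and bounding their velocities by the maximum norm of $w$ costs a factor $|\ln h|^{1/2}$. Gronwall's inequality turns this factor into $h^{-CT}$ on $[0,T]$.

We remove both losses and prove convergence of the coupled scheme.

For the second loss we use the idea of Leng and Qiu \cite{lq2026a,lq2026b}. To estimate the jumps of discontinuous Galerkin solutions without logarithms, they represent a difference of two point values by one \emph{interface Green's function}, whose source has mean zero. They bound it in a weighted norm and sum the resulting pointwise estimates by Fubini's theorem. We apply this to a marker and a nearby point of a Lipschitz curve. If $\epsilon$ bounds the squared energy error, the factor $|\ln h|$ is then replaced by $\ln(\epsilon/h)$ (Lemma \ref{green} and Lemma \ref{fubini}).

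For the first loss we modify the exact velocity so that its kink follows the numerical fiber. A correction of this type was introduced by Fischer and Hensel \cite{fh2020} in their proof of weak--strong uniqueness for two-phase flow. Here we put the kink at distance $O(\epsilon)$ \emph{outside} the numerical fiber (Lemma \ref{comparison}). Every marker then sees only the smooth extension of the interior velocity, and the oscillating interpolation error disappears. Together, the two devices give a discrete form of the inequality $\dot\epsilon\le C\epsilon\ln(\epsilon/h)$, which keeps $\epsilon/h$ bounded on $[0,T]$. This is Theorem \ref{main}. A duality argument then gives almost first order convergence for the Peskin problem in Theorem \ref{first}.

Section \ref{sec2} fixes the notation, and Section \ref{sec3} describes the model, the schemes and some standard tools. The results are stated in Section \ref{sec4} and proved in Section \ref{sec5}. Section \ref{sec6} lists what remains open. The appendices contain the Fubini-type estimate, the comparison velocity, and the proof of a corollary.

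\section{Notations}\label{sec2}
Let $\Omega=\mathbb R^2/\mathbb Z^2$ and $\mathbb S=\mathbb R/\mathbb Z$. Functions on $\Omega$ are regarded as periodic functions on $\mathbb R^2$. For points of $\Omega$, $|x-z|$ is the periodic distance, and $B(z,r)$ is a disc. The inner product and norm of $L^2(\Omega)$ are $(\cdot,\cdot)$ and $\|\cdot\|$. The inner product of $L^2(\mathbb S)$ is $\langle\cdot,\cdot\rangle$, and the norm of $H^s(\mathbb S)$ is $\|\cdot\|_s$. A prime denotes the derivative in $\theta\in\mathbb S$, and $\|e\|_1^2=\|e\|_0^2+\|e'\|_0^2$. On both sets, $\|\cdot\|_\infty$ is the maximum norm. We write $\nabla^\perp=(-\partial_2,\partial_1)$.

Let $1/h$ be an integer and $\mathbb G=h\mathbb Z^2/\mathbb Z^2$. The pressure lives on $\mathbb G$, and the $i$-th velocity component on $\mathbb G_i=\mathbb G+\lambda h{\bm e}_i$. Here $\lambda=1$ gives the collocated grid and $\lambda=\frac12$ the staggered (MAC) grid. A function on a translate of $\mathbb G$ is identified with the function that is constant on the squares of side $h$ centered at the grid points. We set
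\begin{align*}
D_j^\pm f=\pm\frac{f(\cdot\pm h{\bm e}_j)-f}{h},\qquad
D_jf=\frac{f(\cdot+\lambda h{\bm e}_j)-f(\cdot-\lambda h{\bm e}_j)}{2\lambda h},
\end{align*}
and $D=(D_1,D_2)$, $\nabla_h=(D_1^+,D_2^+)$, $\Delta_h=\sum_jD_j^-D_j^+$. Let $\mathbb V_h$ be the space of discrete velocities and
\begin{align*}
\mathbb V_h^0=\Big\{w\in\mathbb V_h:\ D\cdot w=0,\ \int_\Omega w=0\Big\}.
\end{align*}
For $w\in\mathbb V_h$, $\widehat w_i$ is the continuous piecewise bilinear interpolant of $w_i$ on $\mathbb G_i$.

The markers are labeled by $\theta_j=jh_\theta$, where $1/h_\theta$ is an integer. A sequence $(Y_j)$ in $\mathbb R^2$ is identified with its piecewise linear interpolant on $\mathbb S$. The corresponding interpolation operator $\cI$ is uniformly bounded on $H^1(\mathbb S)$ and in the maximum norm. The time levels are $t_m=m\tau\le T$, and $f^m=f(\cdot,t_m)$. We assume throughout that
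\begin{align}
h_\theta\le\Lambda h\label{spacing}
\end{align}
for some fixed $\Lambda$. No lower bound on $h_\theta$ is imposed. The constants $C$ and $c$ may depend on the model, the exact solution, $T$, $\Lambda$ and the delta function, but not on $h$, $h_\theta$ or $\tau$.

\section{Immersed boundary methods}\label{sec3}
Let $\rho\ge0$, and let the viscosity be scaled to one. The velocity $u$, the pressure $p$ and the fiber $X:\mathbb S\times[0,T]\to\mathbb R^2$ satisfy
\begin{subequations}\label{model}
\begin{gather}
\rho(\partial_tu,\varphi)+(\nabla u-pI-\rho\,u\otimes u,\nabla\varphi)=\langle F,\varphi\circ X\rangle\quad\forall\varphi\in W^{1,\infty}(\Omega)^2,\label{model:1}\\
\nabla\cdot u=0,\qquad \partial_tX=u\circ X,\qquad F=\big(\nabla W(X')\big)'.\label{model:2}
\end{gather}
\end{subequations}
The mean $\bar u$ of $u$ is constant in time. For $\rho=0$ this is imposed as a normalization. We make two assumptions.

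\smallskip
\noindent(A1) The map $X$ is smooth, and $X(\cdot,t)$ embeds $\mathbb S$ in $\Omega$. Its image $\Gamma(t)$ separates an interior $\Omega^-(t)$ from an exterior $\Omega^+(t)$. The velocity is continuous, and $u$ and $p$ are smooth in space and time up to the interface on each side.

\smallskip
\noindent(A2) The energy density $W:\mathbb R^2\to\mathbb R$ has a globally Lipschitz gradient and is smooth near the range $\mathcal K$ of $X'$. For some $c_0>0$ and all $\alpha\in\mathbb R^2$, $\xi\in\mathcal K$,
\begin{align*}
W(\alpha|\xi):=W(\alpha)-W(\xi)-\nabla W(\xi)\cdot(\alpha-\xi)\ge c_0|\alpha-\xi|^2.
\end{align*}

Assumption (A2) holds for Hooke's law $W(\xi)=\frac12|\xi|^2$. It also holds for a fiber with a rest length, $W(\xi)=\frac12(|\xi|-l_0)_+^2$, provided that $|X'|>l_0$. Indeed, this $W$ is convex, has a positive definite Hessian near $\mathcal K$, and grows quadratically.

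Write $u=\bar u+\nabla^\perp\psi$ with $\psi(X(0,t),t)=0$. The stream function $\psi$ is piecewise smooth. Since $\psi$ and $\nabla\psi$ do not jump across $\Gamma$, neither does $\partial_t\psi$. Hence $\psi\in C^{1,1}(\Omega\times[0,T])$. Let $\psi^-$ be a smooth extension to $\Omega\times[0,T]$ of the interior part of $\psi$, and put
\begin{align}
v=\bar u+\nabla^\perp\psi^-,\qquad\kappa=\psi-\psi^-.\label{split}
\end{align}
Then $v$ is smooth and $\partial_tX=v\circ X$. The function $\kappa\in C^{1,1}$ vanishes on $\Omega^-$, so $|\nabla\kappa|\le C\operatorname{dist}(\cdot,\Gamma)$. We write $S_r=\{x:\operatorname{dist}(x,\Gamma)<r\}$.

\subsection{IB schemes for (\ref{model})}
Let $\delta_h(x)=h^{-2}\phi(x_1/h)\phi(x_2/h)$, extended periodically. We assume that $\phi$ is Lipschitz, has compact support, and satisfies
\begin{align}
\sum_{j\in\mathbb Z}\phi(r-j)=1,\qquad\sum_{j\in\mathbb Z}(r-j)\phi(r-j)=0\qquad\forall r\in\mathbb R.\label{moments}
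\end{align}
This includes the hat function and Peskin's four-point function \cite{p2002}. Velocities are interpolated by
\begin{align*}
(J_hw)_i(y)=h^2\sum_{x\in\mathbb G_i}w_i(x)\delta_h(x-y).
\end{align*}
For $x\in\mathbb G_i$, let $B_{ij}(w)(x)$ be the product of $w_i$ and $w_j$ at $x+\frac h2{\bm e}_j$, each factor being the mean of its two nearest grid values. The convection term is $N_h(w)_i=\sum_jD_j^-B_{ij}(w)$. On the collocated grid, if $D\cdot w=0$, this equals the skew-symmetric form $\frac12(w\cdot D)w+\frac12D\cdot(w\otimes w)$.

Given $u_h^m$ and $Y^m$, the IB method computes
\begin{subequations}\label{IB}
\begin{gather}
F_j^m=\frac1{h_\theta}\Big[\nabla W\Big(\frac{Y_{j+1}^m-Y_j^m}{h_\theta}\Big)-\nabla W\Big(\frac{Y_j^m-Y_{j-1}^m}{h_\theta}\Big)\Big],\\
\rho\Big(\frac{u_h^{m+1}-u_h^m}{\tau}+N_h(u_h^m)\Big)-\Delta_hu_h^{m+1}+Dp_h^{m+1}=h_\theta\sum_jF_j^m\delta_h(\cdot-Y_j^m),\\
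u_h^{m+1}\in\bar u+\mathbb V_h^0,\qquad Y_j^{m+1}=Y_j^m+\tau J_hu_h^{m+1}(Y_j^m).
\end{gather}
\end{subequations}
The spread force and $N_h$ have mean zero. By summation by parts, $u_h^{m+1}$ is therefore the unique element of $\bar u+\mathbb V_h^0$ such that, for all $w\in\mathbb V_h^0$,
\begin{align}
\frac\rho\tau(u_h^{m+1}-u_h^m,w)+\big(\nabla_hu_h^{m+1}-\rho B(u_h^m),\nabla_hw\big)
=-\big\langle\nabla W((Y^m)'),(\cI(J_hw\circ Y^m))'\big\rangle.\label{eIB}
\end{align}

Let $P$ be the $L^2$ projection onto the grid functions on $\mathbb G+\lambda h({\bm e}_1+{\bm e}_2)$. For a divergence-free field $\varphi=\bar\varphi+\nabla^\perp\chi$ with mean $\bar\varphi$, define
\begin{align*}
\Pi\varphi=\bar\varphi+(-D_2P\chi,D_1P\chi).
\end{align*}
The initial values are $Y^0=\cI X^0$ and $u_h^0=\Pi u^0$.

\subsection{Auxiliary results}
A \emph{local average} of $f$ is a grid function $Af(x)=\int k(y-x)f(y)\,dy$, where $\int k=1$, $|k|\le Ch^{-2}$, and $k$ is supported in $B(0,Ch)$. Local averages are uniformly bounded on $L^2$ and on $L^\infty$. Let $\omega_h(f)=\sup_{|y|\le h}\|f(\cdot+y)-f\|$.

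\begin{lemma}[Local averages]\label{average}
For $f\in L^2(\Omega)$ and $w\in\mathbb V_h$, we have $\|Af-f\|\le C\omega_h(f)$ and
\begin{align*}
|(f,\partial_j\widehat w_i-D_j^+w_i)|+|(f,\partial_j\widehat w_i-D_jw_i)|\le C\omega_h(f)\|\nabla_hw\|.
\end{align*}
\end{lemma}
\begin{proof}
The first bound follows from $|Af-f|(x)\le Ch^{-2}\int_{|y|\le Ch}|f(x+y)-f(x)|\,dy$. Next, $(f,\partial_j\widehat w_i)=(Af,D_j^+w_i)$, where the kernel of $A$ is the normalized product of an indicator function in direction $j$ and a hat function in the other direction. Finally, $D_jw_i$ is a translate of $D_j^+w_i$ or the mean of two translates, by distances at most $h$.
\end{proof}

\begin{lemma}[Properties of $\Pi$]\label{Pi}
Let $\varphi=\bar\varphi+\nabla^\perp\chi\in H^1(\Omega)^2$.

(1) We have $\Pi\varphi-\bar\varphi\in\mathbb V_h^0$, and $(\Pi\nabla^\perp\chi,w)=-(\chi,D_1w_2-D_2w_1)$ for $w\in\mathbb V_h$.

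(2) The functions $(\Pi\varphi)_i$ and $D_j^+(\Pi\varphi)_i$ are local averages of $\varphi_i$ and $\partial_j\varphi_i$. Their kernels satisfy $h^2\sum_{x\in\mathbb G_i}k(y-x)=1$ for almost every $y$.

(3) There is a constant $R$ such that $J_h\Pi\varphi$ near $y$ depends only on $\varphi$ in $B(y,Rh)$, and equals $\varphi$ if $\varphi$ is affine there. Near $y$ it is bounded by $C\|\varphi\|_{L^\infty(B(y,Rh))}$, and its Lipschitz constant is at most $C\|\nabla\varphi\|_{L^\infty(B(y,Rh))}$. In particular, $\|J_h\Pi v-v\|_{W^{1,\infty}}\le Ch$.
\end{lemma}
\begin{proof}
Part (1) holds because the $D_j$ commute and are skew-adjoint, and because $D_1w_2-D_2w_1$ lies in the range of $P$. A difference quotient is the mean of a derivative over a segment. Hence the kernels in (2) are convolutions of the normalized indicator of a cell with uniform measures on segments, which proves (2). The kernel of $(\Pi\varphi)_i$ is even, and $J_h$ reproduces affine functions by (\ref{moments}). With $|\delta_h|+h|\nabla\delta_h|\le Ch^{-2}$, this gives (3).
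\end{proof}

\begin{lemma}[Discrete Sobolev inequalities]\label{sobolev}
For $w\in\mathbb V_h^0$, we have $\|\widehat w\|\le C\|w\|$, $\|\nabla\widehat w\|\le C\|\nabla_hw\|$ and
\begin{align*}
\|w\|\le C\|\nabla_hw\|,\qquad\|w\|_{L^4}^2\le C\|w\|\|\nabla_hw\|,\qquad\|w\|_\infty\le C|\ln h|^{1/2}\|\nabla_hw\|.
\end{align*}
\end{lemma}
\begin{proof}
The $L^q$ norms of $w$ and $\widehat w$ are equivalent, and $\widehat w$ has mean zero. The displayed bounds are then the Poincar\'e, Ladyzhenskaya and discrete Sobolev inequalities for $\widehat w$. For the last one, see \cite[Section 4.9]{bs2008}.
\end{proof}

\begin{lemma}[Single layer potential]\label{layer}
For a smooth $\xi:\mathbb S\to\mathbb R^2$, let $(V,Q)$ be the solution with mean zero of $\nabla\cdot V=0$ and
\begin{align}
(\nabla V-QI,\nabla\varphi)=\langle\xi,\varphi\circ X\rangle\quad\text{for all $\varphi\in H^1(\Omega)^2$ with mean zero}.\label{dual}
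\end{align}
Let $\mathcal L$ be the Fourier multiplier on $\mathbb S$ with symbol $\frac\pi2|l|$, $l\in\mathbb Z$. For $s>0$, uniformly in $t\in[0,T]$,
\begin{align*}
\|V\|_{H^{s+3/2}(\Omega^\pm)}+\|Q\|_{H^{s+1/2}(\Omega^\pm)}\le C\|\xi\|_s,\qquad\|(V\circ X)''+\mathcal L\xi\|_0\le C\|\xi\|_0.
\end{align*}
\end{lemma}
\begin{proof}
Near the origin, the periodic Stokeslet differs from $\frac1{4\pi}(-\ln|x|\,I+x\otimes x/|x|^2)$ by a smooth function. The first estimate is thus the classical mapping property of the Stokes single layer potential on a smooth curve \cite{hw2008}. The kernel of $\xi\mapsto V\circ X$ is $-\frac1{4\pi}\ln|2\sin\pi(\theta-\vartheta)|\,I$ plus a smooth function of $(\theta,\vartheta)$, as in \cite{mrs2019}. The logarithmic part has symbol $1/(8\pi|l|)$ for $l\neq0$, which gives the second estimate.
\end{proof}

\section{Main results for immersed boundary methods}\label{sec4}
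Our first result covers Navier--Stokes and Stokes flow, both grids, and every tension law that satisfies (A2). It makes no assumption on the numerical solution. It is proved in Subsection \ref{sec5:1}.

\begin{theorem}\label{main}
Let $\rho\ge0$, and assume {\rm(A1)}, {\rm(A2)}, (\ref{spacing}) and (\ref{moments}). There are $h_0,c_*,C>0$ such that, for $h\le h_0$ and $\tau\le c_*h$, the solution of (\ref{IB}) satisfies
\begin{align}
\max_{t_m\le T}\Big(\|Y^m-X^m\|_{H^1(\mathbb S)}^2+\rho\|u_h^m-u^m\|^2\Big)+\tau\sum_{0<t_m\le T}\|u_h^m-u^m\|^2&\le Ch,\label{main:1}\\
\tau\sum_{0<t_m\le T}\|u_h^m-u^m\|_\infty^2&\le Ch|\ln h|.\label{main:2}
\end{align}
\end{theorem}

The field $J_hu_h$ is not divergence-free, so the scheme leaks area \cite{g2012,pp1993}. The next corollary, proved in Appendix \ref{appC}, bounds the leak to first order. It also shows that the numerical fiber can fold only on the scale of the grid. Let $\mathcal A(Y)=\frac12\int_{\mathbb S}Y\times Y'\,d\theta$ be the signed enclosed area.

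\begin{corollary}\label{area}
Under the assumptions of Theorem \ref{main}, for $t_m\le T$ and $\theta,\vartheta\in\mathbb S$,
\begin{gather*}
|\mathcal A(Y^m)-\mathcal A(Y^0)|\le Ch,\\
c\operatorname{dist}(\theta,\vartheta)-Ch\le|Y^m(\theta)-Y^m(\vartheta)|\le C\operatorname{dist}(\theta,\vartheta)+Ch.
\end{gather*}
\end{corollary}

For the Peskin problem, the moving fiber converges at almost the rate of the static estimate (\ref{mori}). This is proved in Subsection \ref{sec5:2}.

\begin{theorem}\label{first}
In Theorem \ref{main}, let $\rho=0$ and $W(\xi)=\frac12|\xi|^2$. For every $\gamma\in(0,\frac12)$ there is $C_\gamma$ such that, for sufficiently small $h$,
\begin{align}
\max_{t_m\le T}\|Y^m-X^m\|_\infty+\tau\sum_{0<t_m\le T}\|\nabla_hu_h^m-\nabla u^m\|^2\le C_\gamma h^{1-\gamma}.\label{first:1}
\end{align}
\end{theorem}

\begin{remark}
The gradient estimate in (\ref{first:1}) is optimal up to $\gamma$. Indeed, $\nabla u$ jumps wherever $F$ has a tangential component. An arc oblique to the axes cuts at least $c/h$ cells into two parts of comparable area. If the jump is nonzero on such an arc, every grid function has squared $L^2$ distance at least $ch$ from $\nabla u$.
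\end{remark}

\section{Proofs of Theorem \ref{main} and Theorem \ref{first}}\label{sec5}
For $3h\le\epsilon\le1$ and $z\in\Omega$, define
\begin{align}
\sigma_z(x)=\frac{\epsilon}{|x-z|+\epsilon},\qquad L=\ln\frac\epsilon h.\label{weight}
\end{align}
This is the weight of \cite{lq2026b}, with the mesh size replaced by $\epsilon$. The next lemma is a localized discrete Sobolev inequality. Its exponent $\frac34$ must be below $1$ for the Green's function estimate, and above $\frac12$ for the integration along the fiber in Lemma \ref{fubini}.

\begin{lemma}\label{green}
Let $w\in\mathbb V_h$ and $y,y_1\in B(z,C_0\epsilon)$. With $C$ depending on $C_0$,
\begin{align}
|J_hw(y)-\widehat w(z)|&\le CL^{1/2}\|\sigma_z^{3/4}\nabla\widehat w\|,\label{green:1}\\
|J_hw(y)-J_hw(y_1)|&\le Ch^{-1}|y-y_1|\,\|\sigma_z^{3/4}\nabla\widehat w\|.\label{green:2}
\end{align}
\end{lemma}
\begin{proof}
Fix a component $i$. For each point $x$, choose a square of side $h$ with vertices in $\mathbb G_i$ that contains $x$. Let $\mu_x$ be the bilinear function on this square, extended by zero, that represents evaluation at $x$ of bilinear functions. Then $\int\mu_x=1$ and $|\mu_x|\le Ch^{-2}$. Define the interface Green's function $G$ on $\Omega$ by
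\begin{align*}
-\Delta G=h^2\sum_{x\in\mathbb G_i}\delta_h(x-y)\mu_x-\mu_z.
\end{align*}
The source has mean zero by (\ref{moments}), and $(J_hw)_i(y)-\widehat w_i(z)=(\nabla G,\nabla\widehat w_i)$.

The source is bounded by $Ch^{-2}$ and supported in $B(y,Ch)\cup B(z,Ch)$, which lies in some $B(z,C_1\epsilon)$. The first and second derivatives of the periodic fundamental solution are bounded by $C|x|^{-1}$ and $C|x|^{-2}$. Using the zero mean in the far field, we obtain
\begin{align*}
|\nabla G(x)|\le C\begin{cases}(|x-y|+h)^{-1}+(|x-z|+h)^{-1},&|x-z|\le2C_1\epsilon,\\ \epsilon|x-z|^{-2},&|x-z|>2C_1\epsilon.\end{cases}
\end{align*}
Hence $\|\sigma_z^{-3/4}\nabla G\|^2\le CL+C\epsilon^{1/2}\int_\epsilon^\infty r^{-3/2}\,dr\le CL$, and (\ref{green:1}) follows.

Since $J_h$ reproduces constants, $|\nabla J_hw(y)|\le Ch^{-1}\|\nabla\widehat w\|_{L^2(B(y,Ch))}$ for almost every $y$. For $y\in B(z,C_0\epsilon)$, we have $\sigma_z\ge c$ on $B(y,Ch)$. This gives (\ref{green:2}).
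\end{proof}

\subsection{Proof of Theorem \ref{main}}\label{sec5:1}
For a number $K\ge2$ to be chosen, put
\begin{align*}
L_m=K\exp(Kt_m),\qquad\epsilon_m=h\exp(L_m).
\end{align*}
Then $\epsilon_m\ge3h$, and the mean value theorem gives
\begin{align}
K\tau\epsilon_mL_m\le\epsilon_{m+1}-\epsilon_m\le K\tau\epsilon_{m+1}L_{m+1}.\label{growth}
\end{align}
Until $K$ is fixed, all constants $C$ are independent of $K$. Let $c_1\le\frac12$ be a small positive constant, also independent of $K$, and let $\epsilon_*$ be as in Lemma \ref{comparison}. For any $K$, we can choose $h_0$ and $c_*$ so that
\begin{align}
\epsilon_m\le\min\{\epsilon_*,h^{1/2}\},\qquad K\epsilon_m^{1/2}L_m\le c_1,\qquad\tau\epsilon_m\le c_1h^2\qquad\text{for }t_m\le T.\label{small}
\end{align}
In particular, $\tau\le h/2$, $\epsilon_mL_m\le c_1$ and $\epsilon_m-\epsilon_{m-1}\le\tau\epsilon_m^{1/2}$.

Let $e^m=Y^m-X^m$. Whenever $\|e^m\|_1^2\le\epsilon_m$, Lemma \ref{comparison} applies to $(t_m,\epsilon_m,e^m)$. It provides a diffeomorphism $\Phi^m$ with inverse $\Theta^m$ and a comparison velocity $\widetilde u^m=\bar u+\nabla^\perp\widetilde\psi^m$. We then define
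\begin{align*}
U^{m+1}=\Pi\widetilde u^m,\qquad w^{m+1}=u_h^{m+1}-U^{m+1}\in\mathbb V_h^0,\qquad b^{m+1}=\cI(J_hw^{m+1}\circ Y^m).
\end{align*}
This is possible for $m=0$, since $\|e^0\|_1\le Ch$. Set $U^0=U^1$, $w^0=u_h^0-U^0$ and $\cD_m=\|\nabla_hw^m\|$. The error energy is
\begin{align*}
\mathcal E^m=\frac\rho2\|w^m\|^2+\mathcal W^m+\frac\tau4\cD_m^2,\qquad
\mathcal W^m=\int_{\mathbb S}W\big((Y^m)'\,\big|\,(X^m)'\big)\,d\theta+c_0\|e^m\|_0^2.
\end{align*}
We prove by induction that
\begin{align}
\mathcal E^m\le c_0\epsilon_m.\label{claim}
\end{align}
By (A2), this bound implies $\|e^m\|_1^2\le\epsilon_m$ and $\rho\|w^m\|\le C\epsilon_m^{1/2}$.

Since $w^0=\Pi(u^0-\widetilde u^0)$, estimate (\ref{cmp:3}) gives $\|w^0\|\le C\epsilon_0$ and $\cD_0\le C$. Thus $\mathcal E^0\le C(\epsilon_0^2+\tau)\le Ch$. As $\epsilon_0\ge Kh$, (\ref{claim}) holds for $m=0$ if $K$ is large.

Assume (\ref{claim}) up to the level $m$, with $t_{m+1}\le T$. We omit the index $m$ on the exact solution and on $Y$, $e$, $\Phi$, $\Theta$, $\epsilon$ and $L$. We write $w=w^{m+1}$ and $b=b^{m+1}$. By (\ref{cmp:1}), Lemma \ref{fubini} applies to $b$.

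\emph{Step 1. The fiber.} By (\ref{cmp:2}) and Lemma \ref{Pi}, $J_hU^{m+1}=J_h\Pi v$ at every marker. Hence
\begin{align}
e^{m+1}-e^m=\tau(a+b),\label{kin}
\end{align}
where
\begin{align*}
a=\cI\big((J_h\Pi v-v)\circ Y\big)+\cI(v\circ Y-v\circ X)+\Big(\cI\partial_tX-\frac{X^{m+1}-X^m}\tau\Big).
\end{align*}
Since $v$ and $X$ are smooth, Lemma \ref{Pi}(3) yields
\begin{align}
\|a\|_1\le C(\|e\|_1+h)\le C\epsilon^{1/2},\qquad\|a\|_\infty\le C(\|e\|_\infty+h).\label{abound}
\end{align}
Let $\alpha=(X^{m+1}-X^m)'$, so that $|\alpha|\le C\tau$. Taylor expansion and (A2) give, pointwise on $\mathbb S$,
\begin{align*}
W\big((Y^{m+1})'\,\big|\,(X^{m+1})'\big)-W(Y'|X')\le{}&\tau\big(\nabla W(Y')-\nabla W(X')\big)\cdot(a+b)'\\
&+\big(\nabla W(Y')-\nabla W(X')-\nabla^2W(X')e'\big)\cdot\alpha\\
&+C\tau^2\big(1+|e'|+|(a+b)'|^2\big).
\end{align*}
The second line is at most $C\tau|e'|^2$. This follows from smoothness where $|e'|$ is small, and from the Lipschitz bound on $\nabla W$ elsewhere. Moreover,
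\begin{align*}
\|e^{m+1}\|_0^2-\|e^m\|_0^2\le2\tau\epsilon^{1/2}\|a+b\|_0+\tau^2\|a+b\|_0^2.
\end{align*}
Lemma \ref{fubini} and (\ref{small}) give $\|b\|_0\le C\cD_{m+1}$ and $\tau\|b\|_1^2\le Cc_1\cD_{m+1}^2$. For small $c_1$, we conclude that
\begin{align}
\mathcal W^{m+1}-\mathcal W^m\le\tau\langle\nabla W(Y')-\nabla W(X'),b'\rangle+\frac\tau4\cD_{m+1}^2+C\tau\epsilon.\label{fiber}
\end{align}

\emph{Step 2. The fluid.} We test (\ref{eIB}) with $w$ and (\ref{model:1}) with $\varphi=\widehat w\circ\Phi$. Subtracting, and using $\langle\nabla W(X'),b'\rangle=-\langle F,b\rangle$, we find
\begin{align}
\frac\rho\tau(w^{m+1}-w^m,w)+\cD_{m+1}^2+\langle\nabla W(Y')-\nabla W(X'),b'\rangle=I_1+I_2+I_3+I_4,\label{fluid}
\end{align}
where
\begin{align*}
I_1&=\langle F,b-\varphi\circ X\rangle,&I_2&=(\nabla u-pI,\nabla\varphi)-(\nabla_hU^{m+1},\nabla_hw),\\
I_3&=\rho(B(u_h^m),\nabla_hw)-\rho(u\otimes u,\nabla\varphi),&I_4&=\rho(\partial_tu,\varphi)-\frac\rho\tau(U^{m+1}-U^m,w).
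\end{align*}
The term $I_1$ is what remains of (\ref{defect}). By Lemma \ref{fubini},
\begin{align}
|I_1|\le C(\epsilon L)^{1/2}\cD_{m+1}.\label{I1}
\end{align}

Let $f$ be Lipschitz on each of $\Omega^\pm$. The $h$-neighborhood of $\Phi(\Gamma)$ has area at most $Ch$, so $\omega_h(f\circ\Theta)\le Ch^{1/2}$. By a change of variables, $(f,\partial_j\varphi_i)$ and $(f\circ\Theta,\partial_j\widehat w_i)$ differ by at most $C\|\nabla\Phi-I\|\|\nabla\widehat w\|$. Hence (\ref{cmp:1}) and Lemma \ref{average} give
\begin{align}
|(f,\partial_j\varphi_i)-(f\circ\Theta,D_j^+w_i)|+|(f,\partial_j\varphi_i)-(f\circ\Theta,D_jw_i)|\le C\epsilon^{1/2}\cD_{m+1}.\label{transfer}
\end{align}

Lemma \ref{average}, Lemma \ref{Pi}(2) and (\ref{cmp:3}) yield $\|\nabla_hU^{m+1}-(\nabla u)\circ\Theta\|\le C\epsilon^{1/2}$. We apply (\ref{transfer}) to $\nabla u$ and to $p$, and use $D\cdot w=0$, to obtain
\begin{align}
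|I_2|\le C\epsilon^{1/2}\cD_{m+1}.\label{I2}
\end{align}

The velocity $u$ is Lipschitz in space and time, so (\ref{cmp:3}) gives $\|U^m-u^m\|_\infty\le C\epsilon^{1/2}$. Thus $\|B(U^m)-(u\otimes u)\circ\Theta\|\le C\epsilon^{1/2}$. By Lemma \ref{sobolev},
\begin{align*}
\|B(u_h^m)-B(U^m)\|\le C\big(\|w^m\|+\|w^m\|_{L^4}^2\big)\le C\|w^m\|(1+\cD_m).
\end{align*}
With (\ref{transfer}) and the induction hypothesis, this leads to
\begin{align}
|I_3|\le C\epsilon^{1/2}(1+\cD_m)\cD_{m+1}.\label{I3}
\end{align}

If $m=0$, then $U^1=U^0$ and $|I_4|\le C\cD_1$. If $m\ge1$, we write $(\partial_tu,\varphi)=-(\partial_t\psi,\partial_1\varphi_2-\partial_2\varphi_1)$. Since $\partial_t\psi$ is Lipschitz, (\ref{transfer}), Lemma \ref{Pi}(1) and (\ref{cmp:4}) yield
\begin{align*}
|I_4|&\le C\rho\Big(\epsilon^{1/2}+\Big\|\frac{\widetilde\psi^m-\widetilde\psi^{m-1}}\tau-\partial_t\psi\Big\|\Big)\cD_{m+1}
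\le C\rho\big(\epsilon^{1/2}+\|b^m\|_0\big)\cD_{m+1}.
\end{align*}
Here we also used (\ref{kin}) and (\ref{abound}) at the previous step. Lemma \ref{fubini} at that step and the bound $\rho\|w^m\|\le C\epsilon^{1/2}$ give
\begin{align}
|I_4|\le C\big(\epsilon+\epsilon^{1/2}\cD_m+\epsilon L\cD_m^2\big)^{1/2}\cD_{m+1}.\label{I4}
\end{align}

\emph{Step 3. The induction.} Since $\epsilon L\le c_1$ is small, (\ref{I1}), (\ref{I2})--(\ref{I4}) and Young's inequality imply
\begin{align*}
I_1+I_2+I_3+I_4\le\frac14\cD_{m+1}^2+\frac14\cD_m^2+C\epsilon L+C\mathbf 1_{\{m=0\}}.
\end{align*}
We multiply (\ref{fluid}) by $\tau$ and add (\ref{fiber}). The terms with $b'$ cancel, and
\begin{align*}
\mathcal E^{m+1}+\frac\tau4\cD_{m+1}^2\le\mathcal E^m+C\tau\epsilon_mL_m+C\tau\mathbf 1_{\{m=0\}}.
\end{align*}
The same inequality holds at all earlier steps. Summing and using (\ref{growth}), we obtain
\begin{align*}
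\mathcal E^{m+1}+\frac\tau4\sum_{j=1}^{m+1}\cD_j^2\le C_*h+\frac{C_*}K(\epsilon_{m+1}-\epsilon_0)\le\frac{C_*}K\epsilon_{m+1},
\end{align*}
where $C_*$ is independent of $K$ and $m$. Any $K\ge C_*/c_0$ gives (\ref{claim}) at the level $m+1$.

We now fix $K$ and allow the constants to depend on it. We have proved that
\begin{align}
\|e^m\|_1^2\le\epsilon_m\le Ch,\qquad L_m\le C,\qquad\rho\|w^m\|^2+\tau\sum_{j=1}^m\cD_j^2\le Ch.\label{energy}
\end{align}
Since $\|U^m-u^m\|_\infty\le Ch^{1/2}$, Lemma \ref{sobolev} yields (\ref{main:1}) and (\ref{main:2}).\qed

\subsection{Proof of Theorem \ref{first}}\label{sec5:2}
Let $\beta=\gamma/3$, and allow the constants to depend on $\beta$. Put
\begin{align*}
d_m=h+\max_{j\le m}\|e^j\|_\infty.
\end{align*}
By (\ref{energy}), $d_m\le Ch^{1/2}$. We first show that $e^m$ approximately solves $\partial_te+\mathcal Le=0$.

\begin{lemma}\label{residual}
For every smooth $\xi:\mathbb S\to\mathbb R^2$ and $t_{m+1}\le T$,
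\begin{align*}
\Big|\Big\langle\frac{e^{m+1}-e^m}\tau,\xi\Big\rangle+\langle e^m,\mathcal L\xi\rangle\Big|
\le C\big(d_m+(d_m|\ln h|)^{1/2}\cD_{m+1}\big)\|\xi\|_\beta+C(hd_m)^{1/2}\|\xi\|_{\frac12+\beta}.
\end{align*}
\end{lemma}
\begin{proof}
We omit indices as before, and write $d=d_m$ and $\cD=\cD_{m+1}$. Let
\begin{align*}
g=u_h^{m+1}-\Pi u=w+\Pi(\widetilde u-u)\in\mathbb V_h^0.
\end{align*}
The map $\Theta$ moves points by at most $Cd$, so $\|(\nabla u)\circ\Theta-\nabla u\|\le Cd^{1/2}$. Hence (\ref{cmp:3}) gives
\begin{align}
\|g-w\|_\infty\le Cd,\qquad\|\nabla_hg\|\le\cD+Cd^{1/2}.\label{g}
\end{align}
We apply Lemma \ref{fubini} with the identity in place of $\Phi$ and a multiple of $d$ in place of $\epsilon$. With (\ref{kin}), (\ref{abound}) and (\ref{g}), it yields
\begin{align}
\|\tau^{-1}(e^{m+1}-e^m)-\widehat g\circ X\|_0\le Cd+C(d|\ln h|)^{1/2}\cD.\label{res:1}
\end{align}

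Let $(V,Q)$ solve (\ref{dual}). The trace theorem on curves parallel to $\Gamma$ gives
\begin{align}
\|f\|_{L^2(S_r)}\le Cr^{1/2}\|f\|_{H^{1/2+\beta}(\Omega)}.\label{strip}
\end{align}
Extending $\nabla V$ and $Q$ from each side, we deduce from (\ref{strip}) and Lemma \ref{layer} that $\omega_h(\nabla V)+\omega_h(Q)\le Ch^{1/2}\|\xi\|_\beta$.

Next we move the kink of $V$ away from the markers. Write $V=\nabla^\perp\chi$, where $\chi$ has mean zero. Let $\chi^-$ be the extension of $\chi|_{\Omega^-}$ by an operator that is bounded in all Sobolev norms, and let $V^-=\nabla^\perp\chi^-$. Put $r=(R+1)d$. Choose a cutoff $\zeta$ that equals one on $S_r$, vanishes outside $S_{2r}$, and satisfies $|\nabla^j\zeta|\le Cd^{-j}$ for $j\le2$. Define
\begin{align*}
\widetilde V=V-\nabla^\perp\big(\zeta(\chi-\chi^-)\big).
\end{align*}
Then $\widetilde V=V^-$ on $S_r$, and $B(Y(\theta),Rh)\subset B_\theta:=B(X(\theta),r)\subset S_r$. The function $\chi-\chi^-\in H^2(\Omega)$ vanishes on $\Omega^-$. The Poincar\'e inequality along the normals and (\ref{strip}) therefore give
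\begin{align}
\|\nabla(\widetilde V-V)\|\le C\|\nabla^2(\chi-\chi^-)\|_{L^2(S_{2r})}\le Cd^{1/2}\|\xi\|_\beta.\label{thick}
\end{align}
We test (\ref{dual}) with $\widehat g$. Lemma \ref{average}, Lemma \ref{Pi}(2), (\ref{g}), (\ref{thick}) and $D\cdot g=0$ imply
\begin{align}
|\langle\widehat g\circ X,\xi\rangle-(\nabla_hg,\nabla_h\Pi\widetilde V)|\le C(d+d^{1/2}\cD)\|\xi\|_\beta.\label{res:2}
\end{align}

By Lemma \ref{Pi}(2), $(\nabla_h\Pi u,\nabla_h\Pi\widetilde V)$ is a sum of terms $(A^*A\partial_ju_i,\partial_j\widetilde V_i)$. The operator $A^*A$ is local and reproduces constants. Thus $A^*A\partial_ju_i-\partial_ju_i$ is bounded, and it is $O(h)$ outside $S_{Ch}$. By (\ref{strip}) and (\ref{thick}), the $L^1(S_{Cd})$ norms of $\nabla V$ and $\nabla\widetilde V$ are at most $Cd\|\xi\|_\beta$. Consequently,
\begin{align*}
|(\nabla_h\Pi u,\nabla_h\Pi\widetilde V)-(\nabla u,\nabla V)|\le Cd\|\xi\|_\beta.
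\end{align*}
Equation (\ref{model:1}) gives $(\nabla u,\nabla V)=-\langle X',(V\circ X)'\rangle$. In (\ref{eIB}) the operator $\cI$ can be omitted, because $Y'$ is piecewise constant. Hence
\begin{align*}
(\nabla_hu_h^{m+1},\nabla_h\Pi\widetilde V)=-\langle Y',(J_h\Pi V^-\circ Y)'\rangle.
\end{align*}
Setting $q=J_h\Pi V^-\circ Y-V\circ X$, we arrive at
\begin{align}
\big|(\nabla_hg,\nabla_h\Pi\widetilde V)-\langle e,(V\circ X)''\rangle\big|\le|\langle X'',q\rangle|+|\langle e',q'\rangle|+Cd\|\xi\|_\beta.\label{res:3}
\end{align}

It remains to bound $q$. We subtract from $V^-$ its Taylor polynomial at $X(\theta)$ of degree zero or one, and use Lemma \ref{Pi}(3). This gives
\begin{align*}
|q(\theta)|\le C\osc_{B_\theta}V^-,\qquad|q'(\theta)|\le C\osc_{B_\theta}\nabla V^-+C\|\nabla V^-\|_\infty|e'(\theta)|.
\end{align*}
For $0<s<1$, the scaled embedding of $H^{1+s}$ in $L^\infty$ reads
\begin{align*}
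\osc_{B_\theta}f\le C\big(\|\nabla f\|_{L^2(B_\theta)}+d^s|\nabla f|_{H^s(B_\theta)}\big).
\end{align*}
A given point belongs to $B_\theta$ only for $\theta$ in a set of measure at most $Cd$. By Fubini's theorem,
\begin{align*}
\int_{\mathbb S}(\osc_{B_\theta}f)^2\,d\theta\le Cd\big(\|\nabla f\|_{L^2(S_r)}^2+d^{2s}\|\nabla f\|_{H^s(\Omega)}^2\big).
\end{align*}
We use this with $f=V^-$, $s=\frac12+\beta$, and then with $f=\nabla V^-$, $s=\beta$. Together with (\ref{strip}), Lemma \ref{layer} and $\|e'\|_0\le Ch^{1/2}$, it gives
\begin{align*}
\|q\|_0\le Cd\|\xi\|_\beta,\qquad\|q'\|_0\le Cd^{1/2}\|\xi\|_{\frac12+\beta}.
\end{align*}
Finally, Lemma \ref{layer} gives $|\langle e,(V\circ X)''+\mathcal L\xi\rangle|\le Cd\|\xi\|_0$. The assertion now follows from (\ref{res:1}), (\ref{res:2}) and (\ref{res:3}).
\end{proof}

Fix $\vartheta\in\mathbb S$ and $i\in\{1,2\}$, and define
\begin{align*}
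\xi_n(\theta)={\bm e}_i\sum_{|l|\le1/h}\Big(1-\frac\pi2\tau|l|\Big)^n\cos\big(2\pi l(\theta-\vartheta)\big).
\end{align*}
Then $\xi_{n+1}=\xi_n-\tau\mathcal L\xi_n$. Since $\tau\le h/2$, the coefficients lie in $[0,\exp(-\frac\pi2t_n|l|)]$. Hence
\begin{align*}
\|\xi_n\|_s\le C(t_n+h)^{-\frac12-s}\qquad\text{for }0\le s\le1,\ t_n\le T.
\end{align*}
The Cauchy--Schwarz inequality for Fourier coefficients and (\ref{energy}) give
\begin{align*}
|e_i^m(\vartheta)-\langle e^m,\xi_0\rangle|\le Ch^{1/2}\|e^m\|_1\le Ch,\qquad|\langle e^0,\xi_m\rangle|\le C\|e^0\|_1\le Ch.
\end{align*}
We apply Lemma \ref{residual} at the step $j$ with $\xi=\xi_{m-1-j}$, multiply by $\tau$, and sum over $j<m$. The expressions on the left telescope to $\langle e^m,\xi_0\rangle-\langle e^0,\xi_m\rangle$. On the right we use $\tau\sum_j\cD_j^2\le Ch$ and $\tau\sum_n(t_n+h)^{-1-s}\le Ch^{-s}$ for $s=\beta,2\beta$. The result is
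\begin{align*}
\|e^m\|_\infty\le Ch+C\tau\sum_{n=1}^mt_n^{-\frac12-\beta}d_{m-n}+Cd_m^{1/2}h^{\frac12-\beta}|\ln h|^{1/2}.
\end{align*}
The right side is nondecreasing in $m$, so the left side may be replaced by $d_m$. By Young's inequality,
\begin{align*}
d_m\le Ch^{1-3\beta}+C\tau\sum_{n=1}^mt_n^{-\frac12-\beta}d_{m-n}.
\end{align*}
Multiply by $\exp(-K_1t_m)$ and take the maximum over $m$. Since $\tau\sum_{n\ge1}t_n^{-1/2-\beta}\exp(-K_1t_n)\le CK_1^{\beta-1/2}$, the sum can be absorbed when $K_1$ is large. Thus $d_m\le Ch^{1-\gamma}$.

Finally, $\|\nabla_h\Pi u^m-\nabla u^{m+1}\|\le Ch^{1/2}$ by Lemma \ref{average} and (A1). Hence (\ref{g}) gives $\|\nabla_hu_h^{m+1}-\nabla u^{m+1}\|\le\cD_{m+1}+Cd_m^{1/2}$. With (\ref{energy}), this proves (\ref{first:1}).\qed

\section{Conclusions}\label{sec6}
The standard IB method converges for a closed elastic fiber in a two-dimensional periodic Navier--Stokes or Stokes flow, on the whole interval on which the solution is piecewise smooth. The order is $\frac12$ in the norms of Theorem \ref{main}. For the Peskin problem, the position of the fiber converges with almost first order.

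Some questions remain. For $\rho>0$ or a nonlinear tension law, we have not proved first order convergence of the position. We give no pressure estimate, and our bounds for $C$ and $1/c_*$ grow doubly exponentially in $T$. The proof uses the embedding $H^1(\mathbb S)\subset C^{1/2}(\mathbb S)$, so it does not cover membranes in three dimensions.

\appendix

\section{}\label{appA}
We integrate the pointwise estimates of Lemma \ref{green} along the fiber, following the Fubini-type argument of \cite[Appendix A]{lq2026b}.

\begin{lemma}\label{fubini}
Let $3h\le\epsilon\le1$ and $X=X(\cdot,t)$. Let $\Phi$ be a diffeomorphism of $\Omega$ such that $\Phi-{\rm id}$ is periodic and both $\Phi$ and $\Phi^{-1}$ are $2$-Lipschitz. Let $Y$ be a marker curve with
\begin{align*}
\|Y'-X'\|_0^2\le\epsilon,\qquad\|Y-\Phi\circ X\|_\infty\le C_0\epsilon.
\end{align*}
Then, for $w\in\mathbb V_h^0$ and $b=\cI(J_hw\circ Y)$, with $C$ depending on $C_0$,
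\begin{gather*}
\|b-\widehat w\circ\Phi\circ X\|_0^2\le C\epsilon L\|\nabla_hw\|^2,\qquad\|b'\|_0^2\le C\epsilon h^{-2}\|\nabla_hw\|^2,\\
\|b\|_0^2\le C\|w\|\|\nabla_hw\|+C\epsilon L\|\nabla_hw\|^2.
\end{gather*}
\end{lemma}
\begin{proof}
The curve $Z=\Phi\circ X$ is a bi-Lipschitz embedding. Hence $\{\theta:|Z(\theta)-x|\le r\}$ has measure at most $Cr$ for all $x\in\Omega$ and $r>0$. We also have $\sigma_z\le1$ and $|Y'|^2\le C+2|Y'-X'|^2$. A dyadic decomposition therefore gives
\begin{align*}
\int_{\mathbb S}(1+|Y'|^2)\,\sigma_{Z(\theta)}(x)^{3/2}\,d\theta\le C\sum_{j\ge0}2^{-3j/2}\,2^j\epsilon+2\epsilon\le C\epsilon.
\end{align*}
Put $H(\theta)=\|\sigma_{Z(\theta)}^{3/4}\nabla\widehat w\|$. By Fubini's theorem,
\begin{align}
\int_{\mathbb S}(1+|Y'|^2)H^2\,d\theta\le C\epsilon\|\nabla_hw\|^2.\label{fub}
\end{align}
For $\theta\in(\theta_j,\theta_{j+1})$, both $Y_j$ and $Y_{j+1}$ lie in $B(Z(\theta),C\epsilon)$, by (\ref{spacing}). The value $b(\theta)$ is a convex combination of $J_hw(Y_j)$ and $J_hw(Y_{j+1})$, and $b'(\theta)$ is their difference divided by $h_\theta$. Lemma \ref{green} yields
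\begin{align*}
|b-\widehat w\circ Z|\le CL^{1/2}H,\qquad|b'|\le Ch^{-1}|Y'|H.
\end{align*}
The first two estimates now follow from (\ref{fub}). For the third, we add the trace inequality $\|\widehat w\circ Z\|_0^2\le C\|\widehat w\circ\Phi\|\,\|\widehat w\circ\Phi\|_{H^1(\Omega)}$ on $\Gamma$ and use Lemma \ref{sobolev}.
\end{proof}

\section{}\label{appB}
Here we construct the comparison velocity. Let $n(\theta,t)$ be the unit normal pointing into $\Omega^+(t)$. Fix $r_0\le\frac14$ so that $x=X(\theta,t)+rn(\theta,t)$, $|r|\le r_0$, are smooth coordinates with $|r|=\operatorname{dist}(x,\Gamma(t))$ for all $t$. Let $\zeta_0\in C_0^\infty(-r_0,r_0)$ equal one near $0$. Let $\eta\in C_0^\infty(-1,1)$ be nonnegative with integral one, and write $\eta_\ell=\ell^{-1}\eta(\cdot/\ell)$.

A triple $(t,\epsilon,e)$ is \emph{admissible} if $t\in[0,T]$, $h\le\epsilon\le\epsilon_*$, and $e:\mathbb S\to\mathbb R^2$ satisfies $\|e\|_1^2\le\epsilon$. For such a triple and a constant $M$, define
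\begin{align*}
E(x)=\zeta_0(r)\big[(\eta_\ell*e)(\theta)+M\epsilon\,n(\theta,t)\big],\qquad\ell=(r^2+M^2\epsilon^2)^{1/2},
\end{align*}
and extend $E$ by zero. The term $M\epsilon n$ moves the kink to the outside of the numerical fiber. With $\psi^-$ and $\kappa$ from (\ref{split}), set
\begin{align*}
\Phi={\rm id}+E,\qquad\Theta=\Phi^{-1},\qquad\widetilde\psi=\psi^-+\kappa\circ\Theta,\qquad\widetilde u=\bar u+\nabla^\perp\widetilde\psi.
\end{align*}

\begin{lemma}\label{comparison}
There are constants $M$ and $\epsilon_*\in(0,1]$ with the following property. Let $(t,\epsilon,e)$ be admissible, $Y=X+e$, and $d=\|e\|_\infty+\epsilon$, so that $d\le C\epsilon^{1/2}$. Then $\Phi$ is a diffeomorphism of $\Omega$, both $\Phi$ and $\Theta$ are $2$-Lipschitz, and
\begin{gather}
\|E\|_\infty\le Cd,\qquad\|\nabla E\|\le C\epsilon^{1/2},\qquad\|Y-\Phi\circ X\|_\infty\le C\epsilon,\label{cmp:1}\\
\widetilde u=v\quad\text{on }B(Y(\theta),Rh)\text{ for every }\theta\in\mathbb S,\label{cmp:2}\\
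\|\widetilde u-u\|_\infty\le Cd,\qquad\|\nabla\widetilde u-(\nabla u)\circ\Theta\|\le C\epsilon^{1/2}.\label{cmp:3}
\end{gather}
If $\widetilde\psi_\circ$ belongs to a second admissible triple $(t-\tau,\epsilon_\circ,e_\circ)$ with $\epsilon_\circ\le\epsilon$ and $0<\tau\le\epsilon$, then
\begin{align}
\|\widetilde\psi-\widetilde\psi_\circ-\tau\partial_t\psi(t)\|\le C\big(\tau\epsilon^{1/2}+(\epsilon-\epsilon_\circ)+\|e-e_\circ\|_0\big).\label{cmp:4}
\end{align}
\end{lemma}
\begin{proof}
We take $\epsilon_*$ so small that $\zeta_0=1$ on $[-M\epsilon_*,M\epsilon_*]$. Then $\ell\le\frac12$. The first derivatives of $\eta_\ell*e$ in $(\theta,\ell)$ have the form $k_\ell*e'$, and the second derivatives have the form $\ell^{-1}k_\ell*e'$, with fixed kernels $k\in C_0^\infty(-1,1)$. For such kernels,
\begin{align*}
\|k_\ell*e'\|_0\le C\epsilon^{1/2},\qquad\|k_\ell*e'\|_\infty\le C\min\big\{(\epsilon/\ell)^{1/2},\ \|e\|_\infty/\ell\big\}.
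\end{align*}
Moreover, $\ell\ge\max\{|r|,M\epsilon\}$, $|\partial_r\ell|\le1$ and $|\partial_r^2\ell|\le1/\ell$. It follows that
\begin{align*}
\|\nabla E\|_\infty\le C_1\big(M^{-1/2}+\epsilon^{1/2}+M\epsilon\big),
\end{align*}
with $C_1$ independent of $M$. Fix $M$ so that $C_1M^{-1/2}\le\frac14$ and $2(R+\sqrt{2M})<M$. Then decrease $\epsilon_*$ so that $\|\nabla E\|_\infty\le\frac12$. This proves the assertions on $\Phi$ and $\Theta$. The kernel bounds also give
\begin{align}
\|E\|_\infty+\|r\nabla E\|_\infty\le Cd,\qquad\|\nabla E\|+\|r\nabla^2E\|\le C\epsilon^{1/2}.\label{Ebounds}
\end{align}

By the Cauchy--Schwarz inequality, $\|\eta_\ell*e-e\|_\infty\le(\ell\epsilon)^{1/2}$. At $r=0$, this gives the last bound in (\ref{cmp:1}). At the point $x=X(\theta)-M\epsilon n(\theta)$, it gives $|\Phi(x)-Y(\theta)|\le\sqrt{2M}\,\epsilon$. For $y\in B(Y(\theta),Rh)$, we deduce that
\begin{align*}
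|\Theta(y)-x|\le2(R+\sqrt{2M})\epsilon<M\epsilon.
\end{align*}
Thus $\Theta(y)$ lies in $\Omega^-$, where $\kappa$ vanishes. This proves (\ref{cmp:2}).

We have $|(\nabla\Theta)\circ\Phi-I|\le C|\nabla E|$ and $|(\nabla^2\Theta)\circ\Phi|\le C|\nabla^2E|$. On the support of $E$, we have $|\nabla\kappa|\le C|r|$. The chain rule yields
\begin{align*}
|\nabla(\kappa\circ\Theta)-(\nabla\kappa)\circ\Theta|\circ\Phi&\le C|r||\nabla E|,\\
|\nabla^2(\kappa\circ\Theta)-(\nabla^2\kappa)\circ\Theta|\circ\Phi&\le C\big(|\nabla E|+|r||\nabla^2E|\big).
\end{align*}
Since $\nabla\kappa$ and $\nabla^2\psi^-$ are Lipschitz, (\ref{cmp:3}) follows from (\ref{Ebounds}).

For (\ref{cmp:4}), let $E_\circ$, $\Phi_\circ$ and $\Theta_\circ$ belong to the second triple, and write
\begin{align*}
\widetilde\psi-\widetilde\psi_\circ={}&\psi^-(t)-\psi^-(t-\tau)+\big(\kappa(t)-\kappa(t-\tau)\big)\circ\Theta\\
&+\kappa(t-\tau)\circ\Theta-\kappa(t-\tau)\circ\Theta_\circ.
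\end{align*}
The function $\partial_t\kappa$ is Lipschitz in space and time. Hence the first line differs from $\tau\partial_t\psi(t)$ by at most $C\tau(\tau+d)\le C\tau\epsilon^{1/2}$. The second line has norm at most $C\|E-E_\circ\|$, because $|\Theta-\Theta_\circ|\circ\Phi_\circ\le2|E-E_\circ|$.

We pass from $E_\circ$ to $E$ by changing $\epsilon$, then $t$, then $e$. All intermediate triples are admissible, and the kernel bounds give $\|\partial_\epsilon E\|\le C$. At a fixed point $x$, the derivative $\partial_tE$ is a combination of $\partial_\theta E$, $\partial_rE$ and $\epsilon\partial_tn$ with bounded coefficients, so $\|\partial_tE\|\le C\epsilon^{1/2}$. The change of $e$ contributes at most $C\|e-e_\circ\|_0$, by Young's convolution inequality. This proves (\ref{cmp:4}).
\end{proof}

\section{}\label{appC}
\subsection*{Proof of Corollary \ref{area}}
By (\ref{cmp:1}) and (\ref{energy}), the curve $Y=Y^m$ lies within $Ch$ of the uniformly bi-Lipschitz curve $Z=\Phi^m\circ X^m$. This proves the second assertion.

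Write $Y^{m+1}=Y+\tau(a_0+b)$, where $a_0=\cI(J_h\Pi v\circ Y)$ and $b=b^{m+1}$. Then
\begin{align*}
\mathcal A(Y^{m+1})-\mathcal A(Y)=\tau\int_{\mathbb S}(a_0+b)\times Y'\,d\theta+\tau^2\mathcal A(a_0+b).
\end{align*}
By Lemma \ref{fubini}, $|\mathcal A(a_0+b)|\le C(1+h^{-1}\cD_{m+1}^2)$. Adjacent markers are at most $Ch$ apart, so $\|a_0-v\circ Y\|_\infty\le Ch$. Also $\int(v\circ Y)\times Y'\,d\theta=0$, because $v$ is divergence-free. With $w=w^{m+1}$, integration by parts and the divergence theorem give
\begin{align*}
\int_{\mathbb S}b\times Y'\,d\theta=-\int_{\mathbb S}b'\times(Y-Z)\,d\theta+\int_{\mathbb S}(b-\widehat w\circ Z)\times Z'\,d\theta\pm\int_{\Phi^m(\Omega^-)}\nabla\cdot\widehat w\,dx,
\end{align*}
where the sign depends on the orientation. Each of the three terms is bounded by $Ch^{1/2}\cD_{m+1}$. For the first two, this follows from Lemma \ref{fubini}. For the third, apply Lemma \ref{average} to the indicator of $\Phi^m(\Omega^-)$ and use $D\cdot w=0$. Since $\tau\le h$, we obtain
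\begin{align*}
|\mathcal A(Y^{m+1})-\mathcal A(Y^m)|\le C\tau(h+\cD_{m+1}^2).
\end{align*}
Summation and (\ref{energy}) complete the proof.\qed

\end{document}
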